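\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumitem}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\newtheorem{crl}[prp]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[prp]{Definition}
\newtheorem{eg}[prp]{Example}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\bP{\mathbb P}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\d{\textnormal{d}}
\def\dvol{\textnormal{d}vol}
\def\dv{\textnormal{div}}
\def\ev{\textnormal{ev}}
\def\ov#1{\overline{#1}}
\def\wt#1{\widetilde{#1}}

\title{Positivity of Intersections and\\the Symplectic Cone of a 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the volume and the anti-self-dual periods of a minimal symplectic 4-manifold can be prescribed freely within its deformation class, for every value of $b^+$. We also extend McDuff's deformation-to-isotopy theorem to all $b^+$, up to the direction of the self-dual periods. Furthermore, every closed symplectic 4-manifold which is not rational or ruled can be deformed so that a single ball fills all but an arbitrarily small part of its volume. The proofs replace inflation along curves by positivity of intersections between complex cycles.
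\end{abstract}

\tableofcontents

\section{Introduction}\label{intro_sec}

How far can the cohomology class of a symplectic form on a closed 4-manifold be moved by deforming the form? If $b^+=1$, Seiberg--Witten theory provides pseudoholomorphic curves in many classes, and one can inflate along them. This determines the symplectic cone \cite{LiLiu}, turns deformations into isotopies \cite{McDuffDef,LiLiu}, and solves the ball packing problem \cite{Biran,LiLiu}. If $b^+>1$, only finitely many classes have a nonzero Gromov invariant \cite{Taubes}, and this supply of curves disappears. The known descriptions of symplectic cones and full packings by large balls then depend on extra structure, such as a K\"ahler metric, a fibration, or a circle action. In this paper, we extend all three theorems to arbitrary $b^+$. The price is the loss of control over one point of the sphere $S^{b^+-1}$.\\

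All manifolds are connected. We identify $H_2(X;\R)$ with $H^2(X;\R)$ and write $a\cdot b$ for the intersection form. Two symplectic forms are \textit{deformation equivalent} if they are joined by a smooth path of symplectic forms. An \textit{exceptional class} is the class of a symplectically embedded sphere of self-intersection $-1$, and $(X,\omega)$ is \textit{minimal} if there is none. We call $(X,\omega)$ \textit{rational or ruled} if it is a (possibly trivial) blowup of $\C\bP^2$ or of a sphere bundle over a surface. This never happens when $b^+>1$.

A \textit{polarization} is a maximal positive definite subspace $V\subset H^2(X;\R)$ which is orthogonal to every exceptional class. It splits each class as
$$a=a_++a_-,\qquad a_+\in V,\quad a_-\in V^\perp.$$
Polarizations exist whenever $(X,\omega)$ is not rational or ruled; see Proposition~\ref{exc_prp}. If $(X,\omega)$ is minimal, one can take $V$ to be the space of self-dual harmonic forms of any Riemannian metric. Then $a_-$ is the anti-self-dual part of $a$.

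\begin{thm}\label{cone_thm}
Let $(X,\omega)$ be a closed symplectic 4-manifold which is not rational or ruled, and let $V$ be a polarization. Let $v>0$, and let $e\in V^\perp$ satisfy $e\cdot E>0$ for every exceptional class $E$. Then $\omega$ is deformation equivalent to a symplectic form $\omega'$ with
$$[\omega']_-=e\qquad\textnormal{and}\qquad[\omega']^2=v.$$
\end{thm}

The condition on $e$ is necessary, and it is empty for minimal manifolds. The numbers $e$ and $v$ determine the length of $[\omega']_+$. Thus, $b^-+1$ of the $b_2$ periods of a minimal symplectic 4-manifold are unconstrained. Taking $e=0$ gives the first statement below. The second is proved along with it.

\begin{crl}\label{metric_crl}
Let $(X,\omega)$ be a closed minimal symplectic 4-manifold which is not rational or ruled. Let $\mathcal C\subset H^2(X;\R)$ be the set of classes of forms deformation equivalent to $\omega$.
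\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item For every Riemannian metric on $X$, some self-dual harmonic form has its class in $\mathcal C$.
\item If $a\in H^2(X;\R)$ satisfies $a\cdot b>0$ for every nonzero $b\in\ov{\mathcal C}$, then $a\in\mathcal C$.
\end{enumerate}
\end{crl}

The same periods can be held fixed along a deformation.

\begin{thm}\label{path_thm}
Let $(X,\omega_0)$ and $V$ be as in Theorem~\ref{cone_thm}. Let $\omega_t$, $t\in[0,1]$, be a smooth path of symplectic forms with $[\omega_0]_-=[\omega_1]_-$ and $[\omega_0]^2=[\omega_1]^2$. Then $\omega_t$ is homotopic, through paths of symplectic forms with fixed endpoints, to a path $\omega_t'$ along which $[\omega'_t]_-$ and $[\omega_t']^2$ are constant.
\end{thm}

Let $B(a)=\{z\in\C^2:\pi|z|^2\leq a\}$. If disjoint copies of $B(a_1),\dots,B(a_k)$ embed symplectically in $(X,\omega)$, then $\sum a_i^2<[\omega]^2$ by comparison of volumes. Up to deformation, this is the only obstruction.

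\begin{thm}\label{pack_thm}
Let $(X,\omega)$ and $V$ be as in Theorem~\ref{cone_thm}. Let $a_1,\dots,a_k>0$ satisfy $\sum a_i^2<[\omega]^2$. Then $\omega$ is deformation equivalent to a symplectic form $\omega'$ with $[\omega']_-=[\omega]_-$ and $[\omega']^2=[\omega]^2$ such that $B(a_1)\sqcup\dots\sqcup B(a_k)$ embeds symplectically in $(X,\omega')$.
\end{thm}

In particular, every deformation class with $b^+>1$ contains forms in which one ball occupies as large a fraction of the volume as one wishes. If $b^+=1$, then $V$ is a line and the class $[\omega']$ in these theorems is completely determined. Theorems~\ref{cone_thm}, \ref{path_thm}, and~\ref{pack_thm} then reduce to the results of Li--Liu, McDuff, and Biran cited above, for manifolds which are not rational or ruled. Our proofs use no gauge theory.\\

The substitute for curves is Sullivan's \textit{complex cycles}, that is, closed positive currents \cite{Sullivan}. Their definition is recalled in Section~\ref{currents_sec}. Cattalani proved that a complex cycle intersects a pseudoholomorphic curve positively, and used this to construct taming forms \cite{Cattalani}. He also raised the problem of intersecting two complex cycles \cite[Section~2.2]{Cattalani}, where the potentials of the integrable theory are not available. We need the following answer. An irreducible curve is a \textit{component} of a complex cycle if the cycle has positive mass on it.

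\begin{thm}\label{pos_thm}
Let $S$ and $T$ be complex cycles on a closed almost complex 4-manifold. If no curve of negative self-intersection is a component of both, then $[S]\cdot[T]\geq0$.
\end{thm}

The almost complex structure in Theorem~\ref{pos_thm} need not be tamed. Its proof adapts estimates from the recent solution of Donaldson's tamed-to-compatible conjecture \cite{OpenAI}; see Section~\ref{earlier_subs}.\\

Here is how Theorem~\ref{pos_thm} is used. A class contains a taming form exactly when it is positive on all nonzero complex cycles. For a generic almost complex structure on a minimal manifold, there are no curves of negative self-intersection. The classes of complex cycles therefore form a convex cone on which the intersection form is nonnegative. If $b^+=1$, such a cone lies in the forward light cone and its dual is known. If $b^+>1$, we cannot identify the dual. However, a separation argument shows that it contains a class of square zero with any prescribed anti-self-dual part. Taming classes of any volume are then obtained from this one.\\

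Section~\ref{discussion_sec} discusses the limits of the results and their relation to earlier work. Sections~\ref{currents_sec} and~\ref{curves_sec} collect what we need about currents and curves. Theorem~\ref{pos_thm} is proved in Section~\ref{intersection_sec}. In Section~\ref{taming_sec}, we deduce Proposition~\ref{taming_prp} on the taming cone of a single almost complex structure. It yields Theorems~\ref{cone_thm}, \ref{path_thm}, and~\ref{pack_thm} in Section~\ref{proofs_sec}.

\section{Discussion of results}\label{discussion_sec}

\subsection{Sharpness}

The direction of $[\omega']_+$ cannot be prescribed in Theorem~\ref{cone_thm}. For instance, if $b^+>1$ and the canonical class $K$ is not torsion, then $K\cdot[\omega']>0$ by \cite{Taubes}. The set of possible directions can be more intricate than a hemisphere.

\begin{eg}
Let $N$ be a closed fibered hyperbolic 3-manifold and $X=S^1\times N$, so that $b^+(X)=b_1(N)$. By \cite{FV}, a class of positive square on $X$ is symplectic if and only if its K\"unneth component in $H^1(N;\R)$ lies in the open cone on a fibered face of the Thurston norm ball. The allowed directions thus depend on the fibered faces of $N$.
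\end{eg}

For a fixed almost complex structure, the classes of square zero that we produce have no remaining freedom.

\begin{prp}
Let $\cK$ be the cone of classes of symplectic forms taming a given almost complex structure. If $\beta,\beta'\in\ov\cK$ have square zero and $\beta_-=\beta'_-$, then $\beta=\beta'$.
\end{prp}

\begin{proof}
Since $\beta+\beta'\in\ov\cK$, it has nonnegative square, and so $\beta\cdot\beta'\geq0$. Therefore, $\beta_+\cdot\beta_+'\geq-\beta_-^2=\beta_+^2=(\beta_+')^2$. This gives $(\beta_+-\beta_+')^2\leq0$.
\end{proof}

Rational and ruled manifolds must be excluded from Theorem~\ref{pack_thm}, as two equal balls fill at most half of $\C\bP^2$ \cite{Gr}. The hypothesis of Theorem~\ref{pos_thm} is needed as well, since $S$ and $T$ could be the same curve of negative self-intersection.

\subsection{Earlier work and future directions}\label{earlier_subs}

With $b^+>1$, symplectic cones have been determined for torus bundles over tori \cite{Geiges}, for various torus fibrations \cite{DL}, and for $S^1\times N$ \cite{FV}. See \cite{Li} for a survey and \cite{LiNing} for recent results on K\"ahler surfaces. Li and Usher move the class of a symplectic form along a given symplectic surface of negative square \cite{LiUsher}. Theorem~\ref{cone_thm} requires no such surface. Full packings by large balls are known for tori and K3 surfaces \cite{LMS,EV}, where they come from complex geometry. On a general closed symplectic 4-manifold, full packings are known for sufficiently small balls \cite{BHO}.

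For integrable complex structures, Theorem~\ref{pos_thm} follows from the decomposition theorem of Siu \cite{Siu} and the regularization theorem of Demailly \cite{Demailly}. The idea of describing a cone of positive forms by duality and intersection theory is that of Buchdahl and Lamari \cite{Buchdahl,Lamari}. The duality for taming forms is due to Sullivan and was developed by Li and Zhang \cite{LiZhang}. Almost complex versions of Siu's theorem are discussed in \cite[Appendix~B]{TWZZ}; we do not use them.

The closest analytic work is \cite{OpenAI}. There, a regularized intersection number is used to bound the angles between nearby tangent lines of a positive current. This bound is then played against the transverse displacement to show that the part of the current with positive density is closed. Proposition~\ref{kernel_prp} and Lemma~\ref{closed_lmm} below are adaptations of these two ideas. We smooth by integration along the fiber, as in \cite{Cattalani}, and we show that every level set of the density is closed. The revised version of \cite{OpenAI} also characterizes the compatible cone by an intersection condition; no result of that paper is assumed here. The separation argument in Section~\ref{taming_sec} is a conical version of the Kirszbraun--Minty extension theorem \cite{Minty}.\\

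Our results leave the direction of $[\omega']_+$ undetermined. When $b^+>1$, they therefore do not compute the symplectic cone, do not show that cohomologous deformation equivalent forms are isotopic, and make no claim about packings of the original form $\omega$. They reduce the first two problems to the motion of a point in $S^{b^+-1}$. It would be valuable to know how the class $\beta$ of Proposition~\ref{taming_prp} depends on the almost complex structure.

\section{Preliminaries: currents}\label{currents_sec}

Let $(X,J)$ be a closed almost complex 4-manifold. Fix a Hermitian metric $\langle\cdot,\cdot\rangle$, with Levi-Civita connection $\nabla$ and fundamental form $F=\langle J\cdot,\cdot\rangle$. Let $\bP$ be the bundle of complex lines in $TX$. We identify a line $\ell$ with the bivector $u\wedge Ju$, where $u\in\ell$ is a unit vector. The orthogonal projections onto $\ell$ and $\ell^\perp$ are denoted by $\pi_\ell$ and $\pi_\ell^\perp$. We fix a metric on the total space of the bundle of oriented 2-planes, and write $d$ for distance both there and in $X$. The letters $x$ and $y$ always denote the base points of lines $\ell$ and $m$, respectively.

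The positive constants $c$ and $C$ may change from line to line. They may depend on the metric, on $J$, and on the masses of the currents, but not on points or on the small scale $r$.

\subsection{Complex cycles}

\begin{dfn}
A \textit{complex cycle} is a closed 2-current $T$ such that $T(\alpha)\geq0$ whenever the 2-form $\alpha$ is nonnegative on $\bP$.
\end{dfn}

We allow $T=0$. A complex cycle vanishes on $J$-anti-invariant forms, and its coefficients form a nonnegative Hermitian matrix of measures. Diagonalizing this matrix gives a finite positive measure $\lambda=\lambda_T$ on $\bP$ with
$$T(\alpha)=\int_\bP\alpha(\ell)\,\d\lambda(\ell).$$
Its projection $\mu=\mu_T$ to $X$ is the \textit{mass measure} of $T$, and $\mu(X)=T(F)$. For a bounded Borel function $h$ on $X$, we define the current $hT$ by replacing $\lambda$ with $h\lambda$.

Let $\cP\subset H^2(X;\R)$ be the convex cone of classes of complex cycles. Let $\cK$ be the open convex cone of classes of symplectic forms taming $J$. Every class in $\cK$ has positive square. For a cone $\mathcal A$, put
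$$\mathcal A^*=\{a:a\cdot b\geq0\textnormal{ for all }b\in\mathcal A\}.$$

\begin{prp}[Sullivan \cite{Sullivan}]\label{sullivan_prp}
Suppose $\cK\neq\emptyset$. Then $\cP$ is closed, and $a\in\cK$ if and only if $a\cdot p>0$ for every nonzero $p\in\cP$. Consequently, $\ov\cK=\cP^*$, $\cK^*=\cP$, and $\cK+\cP^*\subset\cK$.
\end{prp}

\begin{proof}
Let $\omega$ be a taming form. Since $T(F)\leq C\,T(\omega)$, the cycles with $T(\omega)=1$ form a weakly compact set, and nonzero cycles have nonzero classes. Thus, $\cP$ is closed. Classes in $\cK$ are clearly positive on $\cP-\{0\}$. If $a\notin\cK$, the affine space of closed forms in the class $a$ misses the open cone of forms positive on $\bP$. The Hahn--Banach theorem then gives a nonzero complex cycle $T$ with $a\cdot[T]\leq0$. The last three statements follow.
\end{proof}

\subsection{Densities}

For a vector field $\xi$ and $\ell=u\wedge Ju$, write $\dv_\ell\,\xi=\langle\nabla_u\xi,u\rangle+\langle\nabla_{Ju}\xi,Ju\rangle$.

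\begin{lmm}\label{variation_lmm}
There is a bounded smooth map $\ell\mapsto H(\ell)\in\ell^\perp$ such that
\begin{equation}\label{variation_eqn}
\int_\bP\big(\dv_\ell\,\xi+\langle H(\ell),\xi\rangle\big)\,\d\lambda(\ell)=0
\end{equation}
for every complex cycle and every smooth vector field $\xi$.
\end{lmm}

\begin{proof}
Let $\eta=\langle J\xi,\cdot\rangle$. Then $\d\eta(u,Ju)=\dv_\ell\,\xi+\langle H(\ell),\xi\rangle$, where
$$\langle H(\ell),\xi\rangle:=\langle(\nabla_uJ)\xi,Ju\rangle-\langle(\nabla_{Ju}J)\xi,u\rangle.$$
Each $\nabla_wJ$ is skew-symmetric and anticommutes with $J$, so it maps $\ell$ to $\ell^\perp$. Therefore, $H(\ell)\perp\ell$. Equation~\eqref{variation_eqn} says that $T(\d\eta)=0$.
\end{proof}

Fix a smooth nonincreasing function $\varphi:[0,\infty)\to[0,\infty)$ which is constant on $[0,1/2]$, vanishes on $[1,\infty)$, and satisfies $\int_{\R^2}\varphi(|z|)\,\d z=1$. For $x\in X$, let $d_x=d(x,\cdot)$. For $r$ below a fixed small $r_0$, define
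\begin{align*}
\nu_r(x)&=r^{-2}\int\varphi(d_x/r)\,\d\mu,\\
\tau_r(x)&=r^{-2}\int\frac{d_x}{r}\,\big|\varphi'(d_x/r)\big|\,\big|\pi_m^\perp\nabla d_x\big|^2\,\d\lambda(m).
\end{align*}
The function $\nu_r$ is smooth. The next lemma is the usual monotonicity formula.

\begin{lmm}\label{mono_lmm}
The functions $\nu_r$ are uniformly bounded and converge pointwise, as $r\to0$, to a Borel function $\theta=\theta_T$. There is a sequence $r_j\to0$ with $\int\tau_{r_j}\,\d\mu\to0$.
\end{lmm}

\begin{proof}
Apply \eqref{variation_eqn} to $\xi=\varphi(d_x/r)\,d_x\nabla d_x$. As $\dv_m(d_x\nabla d_x)=2+O(d_x^2)$, this gives
$$r\,\partial_r\nu_r(x)=\tau_r(x)+O(r)\,\nu_r(x).$$
Since $\tau_r\geq0$, the function $e^{Cr}\nu_r(x)$ is nondecreasing in $r$. This proves the first claim. Integrating gives $\int_0^{r_0}\tau_r(x)\,\d r/r\leq C$ for all $x$. Integrating this against $\mu$ proves the second.
\end{proof}

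We call $\theta$ the \textit{density} of $T$. It is clear that
\begin{equation}\label{ball_eqn}
c\,\mu\big(B_{r/2}(x)\big)\leq r^2\nu_r(x)\leq C\mu\big(B_r(x)\big).
\end{equation}
In particular, $\mu(B_r(x))\leq Cr^2$. Let $\cH^2$ denote two-dimensional Hausdorff measure. By \eqref{ball_eqn} and the standard density theorems \cite[Section~3]{Simon}:
\begin{enumerate}[label=(D\arabic*),leftmargin=*]
\item\label{D1} the set $\{\theta>0\}$ has $\sigma$-finite $\cH^2$-measure, and its $\mu$-null subsets are $\cH^2$-null;
\item\label{D2} the restriction of $\mu$ to $\{\theta=0\}$ vanishes on every Borel set of $\sigma$-finite $\cH^2$-measure.
\end{enumerate}

By \eqref{variation_eqn}, $\lambda$ is a varifold of bounded first variation. Allard's rectifiability theorem \cite[5.5]{Allard} states that the part of such a varifold with positive upper density is rectifiable. In our setting, this says:
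\begin{enumerate}[label=(D\arabic*),leftmargin=*,start=3]
\item\label{D3} the set $\{\theta>0\}$ is countably 2-rectifiable, its approximate tangent planes are complex lines almost everywhere, and $1_{\{\theta>0\}}T$ is the current of integration over it with the complex orientation and multiplicity $\theta$.
\end{enumerate}

\section{Preliminaries: curves}\label{curves_sec}

By an \textit{irreducible curve} we mean the image of a simple pseudoholomorphic map from a closed connected Riemann surface. It is an embedded connected surface away from finitely many points. Two distinct irreducible curves meet in finitely many points, each contributing positively to their intersection number. See \cite[Chapter~2 and Appendix~E]{MS}. We write $T_\Sigma$ for the current of integration over a curve $\Sigma$.

\begin{prp}[Rivi\`ere--Tian \cite{RT}]\label{RT_prp}
In a closed almost complex 4-manifold, a closed integer rectifiable 2-current of finite mass whose oriented tangent planes are complex lines is a finite sum of irreducible curves with positive integer coefficients.
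\end{prp}

The theorem in \cite{RT} assumes that $J$ is locally compatible with a symplectic form. This always holds in dimension 4 \cite[Theorem~1]{Lejmi}.

An \textit{exceptional sphere} is a symplectically embedded sphere of self-intersection $-1$. We use the following results of McDuff \cite{McDuff,McDuffImm}; see \cite{Wendl} for an exposition.

\begin{prp}\label{exc_prp}
Let $(X,\omega)$ be a closed symplectic 4-manifold and $\cE$ be its set of exceptional classes.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item The set $\cE$ is invariant under deformation of $\omega$. For every tamed $J$, each class in $\cE$ is represented by a possibly reducible $J$-holomorphic curve.
\item Being rational or ruled is invariant under deformation, blowup, and blowdown.
\item If $(X,\omega)$ is not rational or ruled, distinct classes in $\cE$ are orthogonal. In particular, $\cE$ is finite.
\end{enumerate}
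\end{prp}

Call a tamed almost complex structure \textit{good} if every irreducible curve of negative self-intersection is an exceptional sphere.

\begin{lmm}\label{good_lmm}
Let $(X,\omega)$ be a closed symplectic 4-manifold.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item Given finitely many disjoint exceptional spheres, there is a good $J$ tamed by $\omega$ for which they are pseudoholomorphic.
\item Given a smooth path $\omega_t$ of symplectic forms, there is a smooth path of good structures $J_t$ tamed by $\omega_t$.
\end{enumerate}
\end{lmm}

\begin{proof}
We use generic transversality for simple curves \cite[Chapter~2]{Wendl}. In (1), choose $J$ making the given spheres pseudoholomorphic and generic on their complement. Any other simple curve, of genus $g$ and class $A$, then has index $2(c_1(A)+g-1)\geq0$. In (2), choose a generic path with generic endpoints. The index of every simple curve is then at least $-1$, and hence at least $0$ because it is even. In both cases, the adjunction inequality gives
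$$A^2\geq c_1(A)+2g-2\geq g-1.$$
If $A^2<0$, then $g=0$, $A^2=-1$, and the adjunction inequality is an equality. The curve is therefore an embedded sphere.
\end{proof}

If $(X,\omega)$ is not rational or ruled, a good $J$ has only finitely many irreducible curves of negative self-intersection, since each class in $\cE$ contains at most one.

\section{Intersections of complex cycles}\label{intersection_sec}

This section proves Theorem~\ref{pos_thm}. We first bound the intersection number from below, up to an error measured by densities. We then show that positive density occurs only along curves.

\begin{prp}\label{kernel_prp}
Let $S$ and $T$ be complex cycles. Then
\begin{equation}\label{lower_eqn}
[S]\cdot[T]\geq-C\int\theta_T\,\d\mu_S.
\end{equation}
Furthermore, for all small $r$,
\begin{equation}\label{angle_eqn}
\iint_{d(x,y)\leq r}d(\ell,m)^2\,\d\lambda_T(\ell)\,\d\lambda_T(m)\leq Cr^4.
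\end{equation}
\end{prp}

\begin{proof}
Choose vector fields $\xi_1,\dots,\xi_N$ which span every tangent space. For $a\in\R^N$, let
$$\Phi_a(x)=\exp_x\Big(\sum a_i\xi_i(x)\Big).$$
For $a$ in a small ball, $\Phi_a$ is a diffeomorphism isotopic to the identity, and each map $\ev_x:a\mapsto\Phi_a(x)$ is a submersion. Let $\sigma_{x,y}$ be the positive measure on the fiber $\ev_x^{-1}(y)$ obtained by dividing $\d a$ by $\dvol$.

Fix a smooth probability density $\rho$ on $\R^N$ which is supported in the unit ball and positive at $0$. Put $\rho_r(a)=r^{-N}\rho(a/r)$ and $k_r(x,y)=\int\rho_r\,\d\sigma_{x,y}$. In suitable coordinates, with bounds uniform in $x$, the map $\ev_x$ is a linear projection $\R^N\to\R^4$. It follows that
\begin{equation}\label{k_eqn}
c\,r^{-4}\,1_{\{d(x,y)\leq cr\}}\leq k_r(x,y)\leq C\,r^{-4}\,1_{\{d(x,y)\leq Cr\}}.
\end{equation}

The current $S_r=\int\rho_r(a)\,\Phi_{a*}S\,\d a$ is closed and homologous to $S$. By integration along the fibers of $\ev_x$, we have $S_r(\alpha)=\int_X\alpha(s_r)\,\dvol$ for the smooth bivector field
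$$s_r(y)=\int_\bP\int\rho_r(a)\,\d\Phi_a(\ell)\,\d\sigma_{x,y}(a)\,\d\lambda_S(\ell).$$
Thus, the 2-form $\dvol(s_r\wedge\cdot)$ is closed and Poincar\'e dual to $[S]$. Evaluating $T$ on it gives
\begin{equation}\label{exact_eqn}
[S]\cdot[T]=\iiint\rho_r(a)\,\dvol\big(\d\Phi_a(\ell)\wedge m\big)\,\d\sigma_{x,y}(a)\,\d\lambda_S(\ell)\,\d\lambda_T(m).
\end{equation}

We estimate the integrand. Let $n$ be the unit bivector proportional to $\d\Phi_a(\ell)$, where $|a|\leq r$ and $\Phi_a(x)=y$. It is an oriented plane at $y$ with $d(n,\ell)\leq Cr$. The self-dual and anti-self-dual parts of a unit simple bivector both have squared norm $1/2$. Therefore,
$$\dvol(n\wedge m)=\langle n^+,m^+\rangle-\langle n^-,m^-\rangle=\tfrac12|n-m|^2-|n^+-m^+|^2.$$
The self-dual part of every complex line is $F/2$, under the metric identification of forms and bivectors. Since $n$ is within $Cr$ of the complex line $\ell$, this gives $|n^+-m^+|\leq Cr$. Also, $|n-m|\geq c\,d(\ell,m)-Cr$. As $|\d\Phi_a(\ell)|$ is close to $1$, we obtain
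$$\dvol\big(\d\Phi_a(\ell)\wedge m\big)\geq c\,d(\ell,m)^2-Cr^2.$$
Combining this with \eqref{k_eqn} and \eqref{exact_eqn},
\begin{align*}
[S]\cdot[T]\geq{}&c\,r^{-4}\iint_{d(x,y)\leq cr}d(\ell,m)^2\,\d\lambda_S(\ell)\,\d\lambda_T(m)\\
&-C\int r^{-2}\mu_T\big(B_{Cr}(x)\big)\,\d\mu_S(x).
\end{align*}
By \eqref{ball_eqn} and Lemma~\ref{mono_lmm}, the last integrand is uniformly bounded and its upper limit as $r\to0$ is at most $C\theta_T(x)$. Dropping the first term and letting $r\to0$ gives \eqref{lower_eqn}. Taking $S=T$ and replacing $r$ with $r/c$ gives \eqref{angle_eqn}.
\end{proof}

The next lemma says that the density is constant in the directions tangent to the cycle.

\begin{lmm}\label{closed_lmm}
If $T$ is a complex cycle with density $\theta$ and $h:\R\to\R$ is a bounded Borel function, then $h(\theta)T$ is closed.
\end{lmm}

\begin{proof}
Let $\ell$ be a complex line at $x$ and $u\in\ell$ be a unit vector. Extend $u$ to a vector field $u'$ near $x$ by parallel transport along the geodesics from $x$. For a line $m$ at a point $y$ near $x$,
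\begin{equation}\label{transport_eqn}
|\pi_m^\perp u'|+|\nabla u'|\leq C\,d(\ell,m).
\end{equation}
Put $\psi=\varphi(d_x/r)$. The derivative of $d(x,y)$ in the variable $x$ along $u$ is $-\langle\nabla d_x,u'\rangle(y)$. Hence
$$-r^2\,\d\nu_r(u)=\int\langle\nabla\psi,\pi_mu'\rangle\,\d\lambda(m)+\int\langle\pi_m^\perp\nabla\psi,\pi_m^\perp u'\rangle\,\d\lambda(m).$$
By \eqref{variation_eqn} with $\xi=\psi u'$, the first integral equals
$$-\int\psi\,\big(\dv_m\,u'+\langle H(m),u'\rangle\big)\,\d\lambda(m).$$
Since $H(m)\perp m$, the expression in parentheses is at most $C\,d(\ell,m)$ in absolute value by \eqref{transport_eqn}. Therefore,
\begin{equation}\label{gradient_eqn}
|\pi_\ell\nabla\nu_r|\leq C\int_{d(x,y)\leq r}d(\ell,m)\Big(r^{-2}+r^{-3}\big|\varphi'(d_x/r)\big|\,\big|\pi_m^\perp\nabla d_x\big|\Big)\,\d\lambda(m).
\end{equation}

We integrate \eqref{gradient_eqn} over $\ell$ and apply the Cauchy--Schwarz inequality together with \eqref{angle_eqn}. The set $\{d(x,y)\leq r\}$ has $\mu\times\mu$-measure at most $Cr^2$, so the first term contributes at most $Cr^{-2}\cdot r^2\cdot r$. Since $\varphi'$ is bounded and supported in $[1/2,1]$,
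$$\int\big|\varphi'(d_x/r)\big|^2\,\big|\pi_m^\perp\nabla d_x\big|^2\,\d\lambda(m)\leq Cr^2\tau_r(x).$$
The second term thus contributes at most $Cr^{-3}\cdot r^2\cdot r\,(\int\tau_r\,\d\mu)^{1/2}$. In total,
$$\int|\pi_\ell\nabla\nu_r|\,\d\lambda(\ell)\leq Cr+C\Big(\int\tau_r\,\d\mu\Big)^{1/2}.$$
This tends to $0$ along the sequence $r_j$ of Lemma~\ref{mono_lmm}.

Suppose first that $h$ is smooth. For every 1-form $\eta$,
$$0=T\big(\d(h(\nu_r)\eta)\big)=T\big(h(\nu_r)\,\d\eta\big)+T\big(h'(\nu_r)\,\d\nu_r\wedge\eta\big).$$
Along $r_j$, the last term tends to $0$. The other term tends to $(h(\theta)T)(\d\eta)$ by dominated convergence. Thus, $h(\theta)T$ is closed. The functions $h$ with this property form a vector space which is closed under bounded pointwise limits, so it contains all bounded Borel functions.
\end{proof}

\begin{prp}\label{decomp_prp}
Every complex cycle $T$ can be written as
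$$T=\sum_jc_jT_{\Sigma_j}+R,$$
where the $\Sigma_j$ are at most countably many distinct irreducible curves, $c_j>0$, the sum converges in mass, and $R$ is a complex cycle whose mass measure vanishes on Borel sets of $\sigma$-finite $\cH^2$-measure. The set $\{\theta_T>0\}-\bigcup_j\Sigma_j$ is $\cH^2$-null.
\end{prp}

\begin{proof}
Let $R=1_{\{\theta=0\}}T$. It is closed by Lemma~\ref{closed_lmm} and has the stated property by \ref{D2}. For $\varepsilon>0$, the current
$$Z_\varepsilon=\theta^{-1}\,1_{\{\theta\geq\varepsilon\}}\,T$$
is closed by Lemma~\ref{closed_lmm}. By \ref{D3}, it is rectifiable with multiplicity one, finite mass, and complex tangent planes. By Proposition~\ref{RT_prp}, it is a finite sum of distinct irreducible curves. The current $\theta Z_\varepsilon=1_{\{\theta\geq\varepsilon\}}T$ is also closed. After removing finitely many points, these curves are disjoint connected embedded surfaces. By the constancy theorem \cite[26.27]{Simon}, $\theta$ is almost everywhere constant on each of them. Letting $\varepsilon\to0$ gives the decomposition. The last claim follows from \ref{D1}.
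\end{proof}

The curves $\Sigma_j$ are exactly the components of $T$, and $R$ has no components.

\begin{proof}[{\bf{\emph{Proof of Theorem \ref{pos_thm}}}}]
Suppose first that $S$ and $T$ have no common component. Let $Y=\{\theta_T>0\}$. By \ref{D1}, the part of $S$ without components has no mass on $Y$. A component of $S$ meets each component of $T$ in a finite set, so it meets $Y$ in an $\cH^2$-null set by Proposition~\ref{decomp_prp}. Therefore, $\mu_S(Y)=0$, and $[S]\cdot[T]\geq0$ by \eqref{lower_eqn}.

In general, decompose $S$ and $T$ by Proposition~\ref{decomp_prp} and expand $[S]\cdot[T]$. The expansion converges absolutely, because the norm of the class of a cycle is bounded by a multiple of its mass. Each term is either the intersection number of two complex cycles with no common component, or a positive multiple of the self-intersection of a common component. Terms of the first kind are nonnegative by the previous paragraph. Terms of the second kind are nonnegative by assumption.
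\end{proof}

\section{The taming cone}\label{taming_sec}

In this section, $J$ is a tamed almost complex structure on a closed 4-manifold $X$. We assume that it has only finitely many irreducible curves $\Sigma_1,\dots,\Sigma_n$ of negative self-intersection. Let $V\subset H^2(X;\R)$ be a maximal positive definite subspace orthogonal to all of them. We write $|a|=\sqrt{|a^2|}$ for $a$ in $V$ or in $V^\perp$. These are Euclidean norms.

Let $\cN=\cP\cap\cP^*$. It is a closed convex cone, and $p^2\geq0$ for every $p\in\cN$.

\begin{lmm}\label{split_lmm}
A class $a$ lies in $\ov\cK$ if and only if $a\in\cN^*$ and $a\cdot[\Sigma_i]\geq0$ for every $i$.
\end{lmm}

\begin{proof}
By Proposition~\ref{decomp_prp}, every complex cycle is of the form $T_0+\sum c_iT_{\Sigma_i}$, where $c_i\geq0$ and $T_0$ is a complex cycle having no $\Sigma_i$ as a component. By Theorem~\ref{pos_thm}, $[T_0]\in\cP^*$. Thus, $\cP$ is generated by $\cN$ and the classes $[\Sigma_i]$. The claim follows from $\ov\cK=\cP^*$.
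\end{proof}

\begin{prp}\label{taming_prp}
Let $e\in V^\perp$ satisfy $e\cdot[\Sigma_i]>0$ for every $i$. Then
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item\label{null_it} there is $\beta\in\ov\cK$ with $\beta_-=e$ and $\beta^2=0$;
\item\label{rec_it} there is $z\in V\cap\ov\cK$ with $z\cdot\alpha>0$ for every $\alpha\in\cK$;
\item\label{vol_it} for every $v>0$, there is $\alpha\in\cK$ with $\alpha_-=e$ and $\alpha^2=v$.
\end{enumerate}
\end{prp}

\begin{proof}
\ref{null_it} Consider the compact convex set
$$D=\{w+e:w\in V,\ |w|\leq|e|\}.$$
We claim that it meets the closed convex cone $\cN^*$. If not, they are separated by a class $p\in\cN^{**}=\cN$ which is strictly negative on $D$. Since $p^2\geq0$, we have $|p_+|\geq|p_-|$. In particular, $p_+\neq0$. Taking $w=|e|\,p_+/|p_+|$ gives
$$p\cdot(w+e)=|e|\,|p_+|+p_-\cdot e\geq|e|\,\big(|p_+|-|p_-|\big)\geq0,$$
which is a contradiction.

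Let $\beta\in D\cap\cN^*$. As $V$ is orthogonal to $[\Sigma_i]$, we have $\beta\cdot[\Sigma_i]=e\cdot[\Sigma_i]>0$. By Lemma~\ref{split_lmm}, $\beta\in\ov\cK$, and so $\beta^2\geq0$. Every class in $D$ has nonpositive square. Therefore, $\beta^2=0$.\\

\ref{rec_it} The projection of $\cK$ to $V$ is an open convex cone. It does not contain $0$, because classes in $\cK$ have positive square. Hence there is $z\in V$ with $z\cdot\alpha=z\cdot\alpha_+>0$ for all $\alpha\in\cK$. By Proposition~\ref{sullivan_prp}, $z\in\cP$. Since $\cN\subset\cP^*$, it follows that $z\in\cN^*$. Also, $z\cdot[\Sigma_i]=0$. By Lemma~\ref{split_lmm}, $z\in\ov\cK$.\\

\ref{vol_it} Fix $\gamma\in\cK$. For small $\varepsilon>0$, the class $e-\varepsilon\gamma_-$ is still positive on every $\Sigma_i$. Let $\beta_\varepsilon$ be the class given by \ref{null_it} for it, and put $\alpha_\varepsilon=\beta_\varepsilon+\varepsilon\gamma$. Then $\alpha_\varepsilon\in\cK$ and $(\alpha_\varepsilon)_-=e$. The classes $\beta_\varepsilon$ are bounded as $\varepsilon\to0$, since their two parts have the same length. Thus,
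$$\alpha_\varepsilon^2=2\varepsilon\,\beta_\varepsilon\cdot\gamma+\varepsilon^2\gamma^2\longrightarrow0.$$
Choose $\varepsilon$ with $\alpha_\varepsilon^2<v$. For $s\geq0$, the class $\alpha_\varepsilon+sz$ lies in $\cK$ and has the same component in $V^\perp$. Its square tends to infinity with $s$, so it equals $v$ for some $s$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs_sec}

The symplectic forms taming a fixed $J$ form a convex set. Any two of them are therefore deformation equivalent.

\begin{proof}[{\bf{\emph{Proof of Theorem \ref{cone_thm}}}}]
By Lemma~\ref{good_lmm}, there is a good $J$ tamed by $\omega$. Its irreducible curves of negative self-intersection are finitely many exceptional spheres. They are orthogonal to $V$, and $e$ is positive on them. Proposition~\ref{taming_prp}\ref{vol_it} gives a form $\omega'$ taming $J$ with $[\omega']_-=e$ and $[\omega']^2=v$.
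\end{proof}

\begin{proof}[{\bf{\emph{Proof of Corollary \ref{metric_crl}}}}]
The first statement is Theorem~\ref{cone_thm} with $e=0$. For the second, take a good $J$ tamed by $\omega$. It has no curves of negative self-intersection, so Theorem~\ref{pos_thm} gives $\cP\subset\cP^*=\ov\cK\subset\ov{\mathcal C}$. Thus, $a$ is positive on $\cP-\{0\}$, and $a\in\cK\subset\mathcal C$ by Proposition~\ref{sullivan_prp}.
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem \ref{path_thm}}}}]
Put $e=[\omega_0]_-$ and $v=[\omega_0]^2$. Choose a path of good structures $J_t$ tamed by $\omega_t$, and let $\cK_t$, $\cP_t$, and $\cN_t$ be the corresponding cones. By Proposition~\ref{exc_prp}, the set $\cE$ of exceptional classes does not depend on $t$, and $\cE\subset\cP_t$. Section~\ref{taming_sec} applies to each $J_t$.

We use the following selection principle three times. Let $U_t$ be nonempty convex subsets of a vector space, such that each point of $U_t$ lies in $U_s$ for all $s$ near $t$. Then a partition of unity on $[0,1]$ gives a smooth path $u_t\in U_t$ with any prescribed endpoints.

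First, we construct a direction in which to increase the volume. Let $E=\sum_{E'\in\cE}E'$ and
$$W_t=\{w\in V:w-E\in\cK_t\}.$$
Since $-E\cdot E'=1$ for every $E'\in\cE$, this convex set is nonempty by Proposition~\ref{taming_prp}\ref{vol_it}. It does not contain $0$, as $E^2\leq0$. If $w\in W_t$ and $p\in\cN_t$, then
$$w\cdot p=(w-E)\cdot p+E\cdot p\geq0.$$
Thus, $W_t\subset\ov{\cK_t}$ by Lemma~\ref{split_lmm}. For $i=0,1$, adding a large multiple of the class $z$ of Proposition~\ref{taming_prp}\ref{rec_it} to an element of $W_i$ gives $w_i\in W_i$ with $w_i\cdot[\omega_i]>0$. Extend $w_0$ and $w_1$ to a smooth path $w_t\in W_t$.

Next, let
$$U_t=\{\alpha\in\cK_t:\alpha_-=e,\ \alpha^2<v\}.$$
This set is convex, because the square is a convex function on $e+V$. It is nonempty by Proposition~\ref{taming_prp}\ref{vol_it}. For small $\varepsilon>0$ and $i=0,1$, the class $\alpha_i=[\omega_i]-\varepsilon w_i$ lies in $U_i$. Extend $\alpha_0$ and $\alpha_1$ to a smooth path $\alpha_t\in U_t$.

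Since $w_t^2>0$ and $\alpha_t^2<v$, the quadratic equation $(\alpha_t+sw_t)^2=v$ has a unique positive root $s(t)$. It depends smoothly on $t$ and equals $\varepsilon$ at both endpoints. The classes
$$a_t=\alpha_t+s(t)w_t\in\cK_t$$
thus form a smooth path from $[\omega_0]$ to $[\omega_1]$ with $(a_t)_-=e$ and $a_t^2=v$.

Finally, let $h_t$ be the harmonic representative of $a_t$ for a fixed metric. Apply the selection principle to the sets of exact forms $\eta$ such that $h_t+\eta$ tames $J_t$. This gives a smooth path $\omega_t'$ from $\omega_0$ to $\omega_1$ such that $\omega_t'$ tames $J_t$ and $[\omega_t']=a_t$. Linear interpolation between $\omega_t$ and $\omega_t'$ is the required homotopy.
\end{proof}

\begin{proof}[{\bf{\emph{Proof of Theorem \ref{pack_thm}}}}]
Let $(\wt X,\wt\omega)$ be the blowup of $(X,\omega)$ along $k$ small disjoint balls. Denote the new exceptional spheres by $\Sigma_1,\dots,\Sigma_k$ and their classes by $E_1,\dots,E_k$. We have an orthogonal splitting
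$$H^2(\wt X;\R)=H^2(X;\R)\oplus\R E_1\oplus\dots\oplus\R E_k,$$
and $V$ is a maximal positive definite subspace of the left side. By Lemma~\ref{good_lmm}, there is a good $J$ tamed by $\wt\omega$ for which the $\Sigma_i$ are pseudoholomorphic.

Let $\Sigma$ be any other irreducible curve of negative self-intersection. It is an exceptional sphere, and $[\Sigma]\neq E_i$ by positivity of intersections. Since $\wt X$ is not rational or ruled, $[\Sigma]\cdot E_i=0$ by Proposition~\ref{exc_prp}. Thus, $\Sigma$ is disjoint from every $\Sigma_i$, and $[\Sigma]$ is an exceptional class of $(X,\omega)$. In particular, $V$ is orthogonal to every irreducible curve of negative self-intersection.

Put
$$e=[\omega]_--\sum a_iE_i\qquad\textnormal{and}\qquad v=[\omega]^2-\sum a_i^2>0.$$
Then $e\cdot E_i=a_i>0$. For $\Sigma$ as above, $e\cdot[\Sigma]=[\omega]\cdot[\Sigma]>0$. By Proposition~\ref{taming_prp}\ref{vol_it}, there is a symplectic form $\Omega$ taming $J$ with $[\Omega]_-=e$ and $[\Omega]^2=v$.

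The forms $(1-s)\wt\omega+s\Omega$, $s\in[0,1]$, all tame $J$, so the $\Sigma_i$ are exceptional spheres for all of them. Blowing down these spheres along the path gives a deformation from $\omega$ to a symplectic form $\omega'$ on $X$; see \cite{MP} and \cite[Chapter~3]{Wendl}. As $\Sigma_i$ has $\Omega$-area $a_i$, the manifold $(X,\omega')$ contains disjoint copies of the balls $B(a_i)$, and
$$[\Omega]=[\omega']-\sum a_iE_i.$$
Therefore, $[\omega']_-=[\omega]_-$ and $[\omega']^2=v+\sum a_i^2=[\omega]^2$.
\end{proof}

\end{document}
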